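\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Stable blowup for negatively curved targets]{Stable blowup for wave maps into negatively curved targets in all supercritical dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

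\begin{document}

\begin{abstract}
We study wave maps from $(1+d)$-dimensional Minkowski space into closed manifolds of negative sectional curvature. For every $d\geq3$ we construct such a manifold together with an explicit, discretely self-similar wave map that blows up in finite time and is asymptotically stable under perturbations without any symmetry. We also show that blowup occurs for targets whose curvature is arbitrarily close to $-1$. The range $d\geq 3$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $(N,g)$ be a Riemannian manifold and let $\R^{1,d}$ be Minkowski space with signature $(-,+,\dots,+)$. A wave map $U:\R^{1,d}\to N$ is a solution of the system that reads
\begin{equation}\label{Eq:WM}
\Box U+\Gamma(U)(\partial^\alpha U,\partial_\alpha U)=0,\qquad \Box=-\partial_t^2+\Delta_x,
\end{equation}
in local coordinates, where $\Gamma$ denotes the Christoffel symbols of $g$. Smooth data launch a unique local smooth solution, and the speed of propagation is finite \cite{ShaStr}. The question is whether the solution stays smooth.

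In the energy-supercritical dimensions $d\geq3$ it need not do so when $N$ is a sphere \cite{Sha,TurSpe,BizBie}. The known explicit self-similar solution is stable, as Donninger and Moscatelli \cite{DonMos2} recently proved without symmetry assumptions. Negative curvature acts against concentration. If $N$ is closed and negatively curved, solutions are globally smooth for $d=1$ \cite{Gu} and, by the theorem of Sterbenz and Tataru \cite{SteTat}, for $d=2$. In high dimensions this fails. Cazenave, Shatah and Tahvildar-Zadeh \cite{CST} found blowup into negatively curved targets for $d\geq7$. Donninger and Glogi\'c \cite{DonGlo} gave explicit examples for $d\geq8$ and proved stability for $d=9$ under corotational perturbations. Very recently, Wei \cite{Wei} obtained existence for $d=6$. To our knowledge, existence has remained open for $d=3,4,5$, see \cite{Glo,Wei}, and \cite{DonGlo} is the only stability result for a negatively curved target.

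We settle both questions in the whole supercritical range. For every $d\geq 3$ we construct a closed negatively curved manifold of dimension $d+2$ that carries an explicit blowup solution which is stable under \emph{all} small perturbations of the data (Theorem \ref{Th:Main}). A simpler construction gives blowup with arbitrarily pinched curvature (Theorem \ref{Th:Pinched}). Thus negative curvature of a closed target guarantees global regularity if and only if $d\leq2$. We do not treat targets of constant curvature, and we do not claim that the stable examples are pinched.

\subsection{Discretely self-similar solutions}
We place the singularity at the origin and use, for $t<0$, the similarity coordinates
\[
\tau=-\log(-t),\qquad \xi=\frac{x}{-t}.
\]
The operators $\nabla,\dv,\Delta$ refer to $\xi$, and $D:=-t\partial_t=\partial_\tau+\xi\cdot\nabla$. Then
\begin{equation}\label{Eq:Box}
t^2\partial^\alpha(F\partial_\alpha G)=-(D+1)(F\,DG)+\dv(F\nabla G),\qquad D\nabla=\nabla D-\nabla .
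\end{equation}
We regard $X_*:=(\tau,\xi)$ as a map into $\R\times\R^d$, with coordinates $(\theta,y)$. It is a diffeomorphism of $\{t<0\}$ onto $\R\times\R^d$ that turns dilations into translations in $\theta$. If $\theta$ is taken to be periodic, $X_*$ becomes discretely self-similar.

We keep this map fixed and design the metric. The strategy of choosing a conserved stress-energy tensor first and the nonlinearity afterwards is due to Tao \cite{Tao}, who used it to produce discretely self-similar blowup for defocusing wave systems. The target in \cite{Wei} is also reconstructed from a profile.

Let $q$ be a symmetric $2$-tensor whose coefficients depend on $y$ only. We set
\begin{gather*}
\mc W_q(X)_I:=t^2\Big[\partial^\alpha\big(q_{IJ}(X)\partial_\alpha X^J\big)-\tfrac12\partial_Iq_{JK}(X)\,\partial^\alpha X^J\partial_\alpha X^K\Big],\\
\Tr q:=t^2q_{IJ}(X_*)\,\partial^\alpha X_*^I\partial_\alpha X_*^J,
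\end{gather*}
and call $q$ \emph{balanced} if $\mc W_q(X_*)=0$. This condition is linear in $q$. For the pullback $e=X_*^*q$ we have
\[
t^{-2}\,\mc W_q(X_*)_I\,\partial_\beta X_*^I=\partial^\alpha e_{\alpha\beta}-\tfrac12\partial_\beta e^\alpha{}_\alpha .
\]
Since $dX_*$ is invertible, $q$ is balanced exactly when the right-hand side vanishes.

Now add a coordinate $b$ and consider a metric $g=db^2+h_b$, where each $h_b$ is a metric of the above type. For $U=(b,X)$, Eq.~\eqref{Eq:WM} becomes
\begin{equation}\label{Eq:Split}
\Box b=\tfrac12(\partial_bh_b)(\partial^\alpha X,\partial_\alpha X),\qquad \mc W_{h_b}(X)=0,
\end{equation}
where $b=b(t,x)$ is inserted into the coefficients of $h_b$. Hence, for a constant $b_1$,
\begin{equation}\label{Eq:Criterion}
(b_1,X_*)\text{ is a wave map}\iff h_{b_1}\text{ is balanced and }\Tr\partial_bh_b\big|_{b=b_1}=0 .
\end{equation}
The trace is Lorentzian, so $\partial_bh_b$ can be trace-free and positive definite at once. A wave map may therefore stay inside a strictly convex hypersurface. This is what makes negative curvature possible.

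\section{Existence of blowup for a negatively curved target manifold}

\noindent Throughout the paper $d\geq3$, and $\B_R\subset\R^d$ is the open ball of radius $R$ about the origin.

\begin{lemma}\label{Lem:Gamma1}
There is a balanced Riemannian metric $\gamma_1$ on $\R\times\overline{\B}_{5/4}$ with $\Tr\gamma_1=0$.
\end{lemma}

\begin{proof}
Define a symmetric tensor $e$ on $\{t<0\}$ by
\[
t^2e_{00}=1,\qquad t^2e_{0i}=\frac2d\xi_i,\qquad
t^2e_{ij}=\frac{\delta_{ij}}d+\frac{6}{(d-1)(d+2)}\Big(\xi_i\xi_j-\frac{|\xi|^2}{d}\delta_{ij}\Big).
\]
It is invariant under dilations, so $e=X_*^*\gamma_1$ for a tensor $\gamma_1$ independent of $\theta$. Clearly $e^\alpha{}_\alpha=0$. Moreover,
\[
\partial_te_{00}=2|t|^{-3}=\partial_{x_i}e_{i0},\qquad \partial_te_{0j}=\tfrac6d\,x_jt^{-4}=\partial_{x_i}e_{ij},
\]
so $\gamma_1$ is balanced. On spatial vectors orthogonal to $\xi$, the form $t^2e$ has the eigenvalue
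\[
\frac1d\Big(1-\frac{6|\xi|^2}{(d-1)(d+2)}\Big)\geq\frac1d\Big(1-\frac35|\xi|^2\Big).
\]
On the $(t,r)$-plane, $r=|x|$, its first entry is $1$ and its determinant is
\[
\frac1d\Big(1+\frac{2(d-4)}{d(d+2)}|\xi|^2\Big)\geq\frac1d\Big(1-\frac2{15}|\xi|^2\Big).
\]
Both quantities are positive for $|\xi|\leq\frac54$.
\end{proof}

The next statement is a version of the warping trick of Farrell and Jones \cite{FarJon}. We prove it in Appendix \ref{Sec:Curv}.

\begin{proposition}\label{Prop:Warp}
Let $h$ be a metric on $\Sp^{d+1}$ and let $\delta>0$. For all sufficiently large $r_0$ there is a metric $dr^2+\sinh^2(r)\,\hat h_r$ on $\R^{d+2}$, with sectional curvatures in $[-1-\delta,-1+\delta]$, such that $\hat h_r=h$ for $r$ near $r_0$ and $\hat h_r$ is the round metric for $r\notin(r_0/2,2r_0)$. The threshold for $r_0$ depends only on $d$, $\delta$, the $C^2$ norm of $h$ and a positive lower bound for $h$.
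\end{proposition}

Closed hyperbolic manifolds exist in every dimension \cite{Bor}. Their fundamental groups are residually finite, so they have finite covers of arbitrarily large injectivity radius. Hence, if a metric on $\R^{d+2}$ is isometric outside a compact set to the exterior of a ball in a space of constant negative curvature, we can substitute a large compact part of it for a ball in a closed manifold of that constant curvature. We refer to this as \emph{closing up}.

\begin{theorem}\label{Th:Pinched}
For every $d\geq3$ and $\delta>0$ there are a closed manifold $N$ of dimension $d+2$, with sectional curvatures in $[-1-\delta,-1+\delta]$, and smooth data for wave maps $\R^{1,d}\to N$, constant outside a compact set, whose evolution does not stay smooth for all future times.
\end{theorem}

\begin{proof}
Embed $(\R/\Z)\times\overline\B_{5/4}$ in $\Sp^{d+1}$ as a tubular neighborhood of a circle. Choose a metric $h$ on $\Sp^{d+1}$ that equals $\gamma_1$ for $|y|\leq\frac65$, apply Proposition \ref{Prop:Warp}, and close up. For $r$ near $r_0$ and $|y|\leq\frac65$, the metric is $dr^2+\sinh^2(r)\gamma_1$. By Lemma \ref{Lem:Gamma1} and \eqref{Eq:Criterion}, $U=(r_0,X_*)$ is a wave map on $\{|\xi|\leq\frac65\}$. Extend its data at $t=-1$ from $\overline\B_1$ to smooth data that are constant outside a compact set. By finite speed of propagation, a smooth solution with these data agrees with $U$ for $|x|\leq-t$. Since $|\partial_tU(t,0)|_g=\sinh(r_0)/|t|$, it cannot be smooth up to $t=0$.
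\end{proof}

\begin{remark}
For $d=3$ one cannot use a solution that depends on $\xi$ only, as in \cite{CST,DonGlo,Wei}. Such a solution is a harmonic map from hyperbolic space in the Klein model. If it is smooth on $\overline\B_1$, the equation at $|\xi|=1$ says that its boundary value is a harmonic map $\Sp^2\to N$, which is constant in negative curvature. The maximum principle, applied on the universal cover of $N$, then makes the solution constant.
\end{remark}

\section{Stability of blowup}

\noindent To obtain stability we choose the metric differently. Write $\rho=|y|$ and let $d\Omega^2$ be the round metric of $\Sp^{d-1}$. By \eqref{Eq:Box}, a tensor $q_1(\rho)d\rho^2+q_2(\rho)d\Omega^2$ is balanced if and only if
\[
(d-1)q_2'=\rho^2(1-\rho^2)q_1'+2\big((d-1)\rho-2\rho^3\big)q_1 .
\]
Two solutions of this equation are
\[
\gamma_*:=\frac{4(d-2)\,|dy|^2}{(d-2+\rho^2)^2},\qquad
\gamma_2:=d\rho^2+\Big(\rho^2-\frac{\rho^4}{d-1}\Big)d\Omega^2=|dy|^2-\frac{\rho^2|dy|^2-(y\cdot dy)^2}{d-1}.
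\]
The first is the round metric of $\Sp^d$, and $y=\xi$ is the self-similar wave map of \cite{TurSpe,BizBie}. For small $|\mu|$, the tensor $\gamma:=\gamma_*+\mu\gamma_2$ is a balanced metric on $\overline\B_{5/4}$.

Let $f(y):=\gamma_1(\partial_\theta,\partial_\theta)^{1/2}>0$. Given positive constants $\kappa,\Lambda,\Lambda',\ve$, we set $m:=2\Lambda/(\kappa\ve)$ and
\begin{equation}\label{Eq:Metric}
\begin{gathered}
g=db^2+h_b,\qquad h_b=\gamma+\ve^2\gamma_1+2bA+b^2B,\\
A=\Lambda f\Big(d\theta^2+\frac{|dy|^2}{d-\rho^2}\Big),\qquad B=\frac{m^2|dy|^2}{d-\rho^2}+\Lambda'A .
\end{gathered}
\end{equation}
Since $\Tr d\theta^2=-1$ and $\Tr|dy|^2=d-|\xi|^2$, we have $\Tr A=0$ and $\Tr B=m^2$. By \eqref{Eq:Criterion},
\[
U_*(t,x):=(0,\tau,\xi)=\Big(0,\,-\log(-t),\,\frac{x}{-t}\Big)
\]
is a wave map for $g$. The following result is proved in Appendix \ref{Sec:Curv}.

\begin{proposition}\label{Prop:Target}
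Fix $\mu$ as above. There are $\Lambda,\ve_0>0$ with the following property. For all $\kappa>0$ and $0<\ve\leq\ve_0$ there are $\Lambda',b_0>0$ and a closed manifold $N$ of dimension $d+2$ and negative sectional curvature that contains
\[
(-b_0,b_0)\times(\R/\ve^{-1}\Z)\times\B_{6/5},
\]
with the metric \eqref{Eq:Metric}, as an open subset.
\end{proposition}

\subsection{Main result}
Let $\mc L$ be the group of linear maps of $\R^{1,d}$ generated by positive dilations and proper orthochronous Lorentz transformations. For $L\in\mc L$ near the identity and $p=(T,x_0)\in\R^{1,d}$, the symmetries of Eq.~\eqref{Eq:WM} produce the solution
\[
U_{p,L}(z):=U_*(L(z-p)),
\]
which blows up at $p$. We write $U[t]=(U(t,\cdot),\partial_tU(t,\cdot))$. Differences of maps are taken in the coordinates $(b,\theta,y)$, with $\theta$ lifted to $\R$.

\begin{theorem}\label{Th:Main}
Let $d\geq3$. The parameters in \eqref{Eq:Metric} can be chosen so that the following holds for the closed, negatively curved target $N$ of Proposition \ref{Prop:Target}. There are $k\in\mathbb N$, $R>1$ and $\delta_0,C,\omega_0>0$ such that for all smooth data $U[-1]$ on $\overline\B_R$ with
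\[
\delta:=\big\|U[-1]-U_*[-1]\big\|_{H^{k+1}\times H^k(\B_R)}\leq\delta_0
\]
there exist $p=(T,x_0)$ and $L\in\mc L$ with $|p|+|L-1|\leq C\delta$ and these properties.
\begin{enumerate}[i)]
\item The wave map $U$ with these data exists and is smooth in the backward lightcone $\mc C_p=\{(t,x):-1\leq t<T,\ |x-x_0|\leq T-t\}$.
\item For $-1\leq t<T$, $l\in\{0,1\}$ and integers $0\leq j\leq k+1-l$,
\[
(T-t)^{j+l-\frac d2}\big\|\partial_t^l(U-U_{p,L})(t,\cdot)\big\|_{\dot H^j(x_0+\B_{T-t})}\leq C\delta\,(T-t)^{\omega_0}.
\]
\item As $t\to T$, the quantity $(T-t)|\partial_tU(t,x_0)|_g$ tends to a positive limit. In particular, $U$ blows up at $p$.
\end{enumerate}
\end{theorem}

\begin{remark}
The weights in ii) make the norms scale invariant. By finite speed of propagation, the theorem yields a nonempty open set of smooth data on $\R^d$ that have no global smooth evolution. The index $k$ is large and we do not try to optimize it.
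\end{remark}

\subsection{Outline of the proof}
The perturbation has three components, one for each of $y$, $\theta$ and $b$. The $b$-component has mass $m$, which tends to infinity as $\ve\to0$. In this limit the linearized system decouples into three parts.

The $y$-component solves the linearized equation for the target metric $\gamma$. For $\mu=0$ its stability is the theorem of Donninger and Moscatelli, the only spectral input that we import. Their theorem allows $d$ neutral modes coming from rotations of the sphere, which are not symmetries of our target. We choose $\mu$ to make these modes decay.

The $\theta$-component is coupled to the heavy field, which increases its inertia by the factor $1+\kappa^2$. It obeys a wave equation with a small speed of propagation, and for large $\kappa$ it converges to a constant. What remains is a fast oscillation whose amplitude decays like $e^{-\tau/2}$.

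An energy estimate that is uniform in $\ve$ transfers these facts to small $\ve>0$. An iteration over dyadic-type time scales then gives nonlinear stability. The parameters are fixed in the order $\mu,\kappa,\Lambda,\ve,\Lambda'$. The linearized equation does not involve $\Lambda'$.

\subsection{Notation}
We set $\mc H^k_R:=H^{k+1}\times H^k(\B_R)$ and $\mc H^k:=\mc H^k_1$. For a function $V(\tau,\xi)$ we write $\mb V(\tau):=(V,DV)(\tau,\cdot)$. The symbol $\mc O(\cdots)$ stands for a linear expression in its arguments whose coefficients are smooth functions of $\xi\in\overline\B_{6/5}$ and of $\ve$, up to $\ve=0$. We abbreviate $s=|\xi|^2$.

\subsection{A uniform energy estimate}
Consider a system of the form
\begin{equation}\label{Eq:Sym}
Dv=\sum_{j=1}^d\mathsf A^j\partial_jv+\mathsf Kv+\mathsf B(\xi)v .
\end{equation}
Here the $\mathsf A^j$ are constant symmetric matrices with $\|\sum_j n_j\mathsf A^j\|\leq|n|$ for $n\in\R^d$, the matrix $\mathsf K$ is constant and skew-symmetric, and $\mathsf B$ is smooth on $\overline\B_{6/5}$. For $R\geq1$ no characteristic enters $\B_R$, so the Cauchy problem on $\B_R$ is well-posed without boundary conditions. The gain from commuting with many derivatives, which we use next, is the same as in \cite{MRRS,DonMos2}.

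\begin{lemma}\label{Lem:Energy}
Let $k\geq d+4+\sup\|\mathsf B\|$. There are $C>0$ and $R_0\in(1,\frac65)$, depending only on $d$, $k$, the size of the system and a bound for $\|\mathsf B\|_{C^k}$, such that for $1\leq R\leq R_0$ every $H^k$ solution of Eq.~\eqref{Eq:Sym} on $[0,\tau_1]\times\B_R$ has the following properties.
\begin{enumerate}[i)]
\item $\|v(\tau)\|_{H^k(\B_R)}\leq Ce^{C\tau}\|v(0)\|_{H^k(\B_R)}$.
\item If $0<\omega\leq\frac12$ and $\|v(\tau)\|_{L^\infty(\B_1)}\leq Me^{-\omega\tau}$ on $[0,\tau_1]$, then on the same interval
\[
\|v(\tau)\|_{H^k(\B_R)}\leq C\big(\|v(0)\|_{H^k(\B_R)}+M\big)e^{-\omega\tau}.
\]
\end{enumerate}
In particular, the constants do not depend on $\mathsf K$ or $\tau_1$.
\end{lemma}

\begin{proof}
By density we may assume that $v$ is smooth. Let $E=\|v\|^2_{L^2(\B_R)}+\|\nabla^kv\|_{L^2(\B_R)}^2$, which is equivalent to $\|v\|^2_{H^k(\B_R)}$. We differentiate Eq.~\eqref{Eq:Sym}, use $\nabla^kD=(D+k)\nabla^k$, and integrate by parts. The terms with $\mathsf K$ vanish, and the boundary terms are nonpositive because $R\geq1$. Hence
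\[
\tfrac12E'\leq\big(\tfrac d2-k+\sup\|\mathsf B\|\big)\|\nabla^kv\|_{L^2}^2+C\|v\|_{H^{k-1}}\|v\|_{H^k}\leq-2E+C\|v\|^2_{L^2(\B_R)},
\]
by interpolation. Sobolev embedding gives $\|v\|^2_{L^2(\B_R)}\leq C\|v\|^2_{L^\infty(\B_1)}+C(R-1)E$. For $R$ close to $1$ we obtain $E'\leq-2E+C\|v\|^2_{L^\infty(\B_1)}$, and both claims follow by integration.
\end{proof}

\subsection{Linear stability modulo symmetries}
Every equation
\begin{equation}\label{Eq:Lin}
(D^2+D-\Delta)V=\mc O(V,DV,\nabla V)
\end{equation}
takes the form \eqref{Eq:Sym} for $v=(V,DV,\nabla V)$, and it generates a strongly continuous semigroup $\mb S(\tau)$ on $\mc H^k$. Let $\mc G$ be a finite-dimensional space spanned by solutions of the forms $G(\xi)$ and $e^\tau G(\xi)$, with $G$ a polynomial. We identify $\mc G$ with the invariant subspace of $\mc H^k$ formed by the data of its elements.

\begin{definition}
Eq.~\eqref{Eq:Lin} is \emph{stable modulo $\mc G$} if, for some $k\geq d+1$, the operator induced by $\mb S(1)$ on $\mc H^k/\mc G$ has spectral radius less than $1$.
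\end{definition}

\begin{lemma}\label{Lem:Decay}
Suppose that Eq.~\eqref{Eq:Lin} is stable modulo $\mc G$. Then there is $\omega\in(0,\frac12]$ such that, for all large $k$ and all $R\geq1$ sufficiently close to $1$ (depending on $k$), every solution $V$ admits a $G\in\mc G$ with
\[
\|\mb V(\tau)-\mb G(\tau)\|_{\mc H^k_R}\leq Ce^{-\omega\tau}\|\mb V(0)\|_{\mc H^k_R},\qquad\tau\geq0 .
\]
In particular, $\|\mb G(0)\|_{\mc H^k_R}\leq (C+1)\|\mb V(0)\|_{\mc H^k_R}$.
\end{lemma}

\begin{proof}
First take $R=1$ and the index $k$ of the definition, and normalize $\|\mb V(0)\|=1$. There are $G_j\in\mc G$ with $\|\mb V(j)-\mb G_j(j)\|\leq Ce^{-\omega j}$, and hence $\|(\mb G_{j+1}-\mb G_j)(j+1)\|\leq Ce^{-\omega j}$. The backward evolution on $\mc G$ is uniformly bounded. So $G_j$ converges to some $G$, and $\|(\mb G-\mb G_j)(j)\|\leq Ce^{-\omega j}$. This proves the estimate in this case. The general case follows from Sobolev embedding and Lemma \ref{Lem:Energy} ii), applied to $V-G$.
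\end{proof}

\subsection{The spherical factor}
For a balanced tensor $q$ in the $y$-variables, let $\mc J_q$ be the linearization of $\mc W_q$ at the map $y=\xi$. It is linear in $q$. If $q$ is a metric, $\mc J_qY=0$ is an equation of the form \eqref{Eq:Lin}. By Poincar\'e invariance, every $\mc J_q$ annihilates the space $\mc G_0$ of functions $Z\xi$, where $Z$ is a Killing field of $\R^{1,d}$. This space is spanned by
\[
e^\tau\xi,\qquad e^\tau e_i,\qquad \xi_ie_j-\xi_je_i,\qquad \beta_i:=e_i-\xi_i\xi ,
\]
with $e_1,\dots,e_d$ the standard basis of $\R^d$. For $q=\gamma_*$, the rotations of $\Sp^d$ give the further solutions $Y_i:=(d-s)e_i$.

We use the following result of Donninger and Moscatelli \cite[Section 2]{DonMos2}. It rests on the mode stability theorems of \cite{WKD} for $d=3$ and \cite{DonMos1} for $d\geq4$. Their target coordinate is $y/\sqrt{d-2}$.

\begin{theorem}[\cite{DonMos2}]\label{Th:DM}
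Let $d\geq3$ and let $k$ be sufficiently large. Then $\mc H^k$ is the direct sum of $\mc G_0\oplus\operatorname{span}\{Y_1,\dots,Y_d\}$ and a closed subspace that is invariant under the semigroup of $\mc J_{\gamma_*}Y=0$ and on which this semigroup decays exponentially.
\end{theorem}

To see how the modes $Y_i$ move with $\mu$, we need a pairing for which $\mc J_q$ is symmetric. Let $I[F]:=u(1,0)$, where $u$ solves the free wave equation on $\R^{1,d}$ with $u(0,\cdot)=0$ and $\partial_tu(0,\cdot)=F$. This is a bounded, $O(d)$-invariant functional on $H^d(\B_1)$. It regularizes integration against the weight $(1-s)^{-(d-1)/2}$, which is used for the same purpose in \cite[Remark 3.3]{Kim}. With the Pochhammer symbol $(\cdot)_n$,
\begin{equation}\label{Eq:Moments}
I[s^n]=\frac{\Delta^n|\xi|^{2n}}{(2n+1)!}=\frac{(d/2)_n}{(3/2)_n}.
\end{equation}
Put $\pi^{ij}:=\delta^{ij}-\xi^i\xi^j$. For vector fields $W\in H^{d+1}(\B_1)$ we have
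\begin{equation}\label{Eq:Parts}
I[\pi^{ij}\partial_iW_j-2\xi^jW_j]=0 .
\end{equation}
Indeed, by density and $O(d)$-invariance it suffices to take $W=s^n\xi$, and then the claim is $(d+2n)I[s^n]=(2n+3)I[s^{n+1}]$.

For maps $y=y(\xi)$ define $\mc E_q(y):=\frac12I[\pi^{ij}q(y)(\partial_iy,\partial_jy)]$. By \eqref{Eq:Box} and \eqref{Eq:Parts}, the first variation of $\mc E_q$ in the direction $W$ is $-I[\mc W_q(y)\cdot W]$. Consequently, for $\tau$-independent $Y$ and $W$,
\begin{equation}\label{Eq:Hessian}
I[\mc J_qY\cdot W]=-\mc E_q''(Y,W)=I[\mc J_qW\cdot Y],
\end{equation}
where $\mc E_q''$ is the Hessian at $y=\xi$. In Appendix \ref{Sec:Comp} we verify that
\begin{equation}\label{Eq:Nonzero}
Q:=I\big[(1+\xi\cdot\nabla)|\beta_1|_{\gamma_*}^2\big]\neq0,\qquad \mc E_{\gamma_2}''(Y_1,Y_1)\neq0 .
\end{equation}

\begin{proposition}\label{Prop:Base}
There are arbitrarily small $\mu\neq0$ for which the equation $\mc J_\gamma Y=0$, with $\gamma=\gamma_*+\mu\gamma_2$, is stable modulo $\mc G_0$.
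\end{proposition}

\begin{proof}
Fix a large $k$. Let $\mb S_\mu$ be the semigroup on $\mc H^k$ and $\mb L_\mu$ its generator. The difference $\mb L_\mu-\mb L_0$ is bounded and analytic in $\mu$, so $\mb S_\mu(\tau)$ is analytic in $\mu$ in operator norm. The semigroups commute with $O(d)$ and leave $\mc G_0$ invariant.

By Theorem \ref{Th:DM}, the operator $\mb S_0(1)$ on $\mc H^k/\mc G_0$ has the semisimple eigenvalue $1$, with eigenspace spanned by the classes of the $Y_i$. The rest of its spectrum lies in a disk of radius less than $1$. For small $\mu$ the rest of the spectrum stays in such a disk, and the Riesz projection associated with the eigenvalue $1$ continues analytically \cite{Kato}. Its range is a copy of the standard representation of $O(d)$. By Schur's lemma, $\mb S_\mu(\tau)$ acts on it as a scalar $e^{\lambda(\mu)\tau}$, where $\lambda$ is real analytic and $\lambda(0)=0$. It suffices to show that $\lambda'(0)\neq0$, for then $\lambda(\mu)<0$ for small $\mu$ of one sign.

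Suppose that $\lambda'(0)=0$. The projection yields an analytic family $\mb Y^\mu\in\mc H^k$ with $\mb Y^0=\mb Y_1$ and $(\mb L_\mu-\lambda(\mu))\mb Y^\mu\in\mc G_0$. Differentiation at $\mu=0$, denoted by a dot, gives
\[
\mb L_0\dot{\mb Y}+\dot{\mb L}\mb Y_1\in\mc G_0 .
\]
Since $\mb L_0$ is the identity on the translation modes, we can alter $\dot{\mb Y}$ so that this element of $\mc G_0$ is a $\tau$-independent mode. After averaging over the stabilizer of $e_1$ in $O(d)$, it is $c_1\beta_1$ for some $c_1\in\R$. If $\dot Y$ is the first component of $\dot{\mb Y}$, this means that
\begin{equation}\label{Eq:FirstOrder}
\mc J_{\gamma_*}(\dot Y+c_1\tau\beta_1)+\mc J_{\gamma_2}Y_1=0 .
\end{equation}

The operator $\mc J_{\gamma_*}$ is $t^2$ times the covariant wave operator plus a curvature term. As $\mc J_{\gamma_*}\beta_1=0$, the product rule gives
\[
\mc J_{\gamma_*}(\tau\beta_1)\cdot\beta_1=-(1+\xi\cdot\nabla)|\beta_1|^2_{\gamma_*}.
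\]
Now pair Eq.~\eqref{Eq:FirstOrder} with $\beta_1$. By \eqref{Eq:Hessian} and $\mc J_{\gamma_*}\beta_1=\mc J_{\gamma_2}\beta_1=0$, we obtain $c_1Q=0$, so $c_1=0$. Pairing with $Y_1$ and using $\mc J_{\gamma_*}Y_1=0$ then gives $\mc E''_{\gamma_2}(Y_1,Y_1)=0$. This contradicts \eqref{Eq:Nonzero}.
\end{proof}

We fix such a $\mu$ from now on.

\subsection{The slow wave equation}
Let $c:=(1+\kappa^2)^{-1/2}$ and $\psi:=1+2Df/f$, where $f=f(\xi)$. The $\theta$-component will be governed in the limit by
\begin{equation}\label{Eq:Slow}
Dw=c^2P,\qquad (D+1)(f^2P)=\dv(f^2\nabla w).
\end{equation}

\begin{lemma}\label{Lem:Slow}
There are $\kappa$, $k$ and $C$, depending only on $d$, such that every solution of Eq.~\eqref{Eq:Slow} on $\B_1$ admits a constant $w_\infty$ with
\[
\big\|(w-w_\infty,\nabla w,P)(\tau)\big\|_{L^\infty(\B_1)}\leq Ce^{-\tau/2}\big\|(\nabla w,P)(0)\big\|_{H^k(\B_1)} .
\]
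\end{lemma}

\begin{proof}
The vector $u=(cP,\nabla w)$ satisfies
\[
D(cP)=c\dv\nabla w-\psi\,cP+2cf^{-1}\nabla f\cdot\nabla w,\qquad D\nabla w=c\nabla(cP)-\nabla w .
\]
This is of the form \eqref{Eq:Sym}, uniformly in $c\in(0,1]$, and we fix $k$ as in Lemma \ref{Lem:Energy}. Moreover,
\[
(D+1)\big(f^2cP,\nabla w\big)=c\,\big(\dv(f^2\nabla w),\nabla(cP)\big).
\]
The backward integral curves of $D$ stay in $\B_1$. Integrating along them gives
\[
\|u(\tau)\|_{L^\infty}\leq Ce^{-\tau}\|u(0)\|_{L^\infty}+Cc\int_0^\tau e^{\tau'-\tau}\|u(\tau')\|_{H^k}\,d\tau' .
\]
Let $M=\sup_{[0,\tau_1]}e^{\tau/2}\|u(\tau)\|_{H^k}$. The last bound and Lemma \ref{Lem:Energy} ii) yield $M\leq C\|u(0)\|_{H^k}+CcM$, with $C$ independent of $c$ and $\tau_1$. Fix $\kappa$ so large that $Cc\leq\frac12$. Then $P$ and $\nabla w$ decay as claimed. Finally, $\partial_\tau w(\tau,0)=c^2P(\tau,0)$, so $w(\tau,0)$ converges at the same rate.
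\end{proof}

We fix this $\kappa$, and we take $\Lambda$ from Proposition \ref{Prop:Target}.

\subsection{Perturbations of the blowup solution}
We linearize Eq.~\eqref{Eq:Split} at $U_*$ by writing
\[
b=f\nu,\qquad \theta=\tau+\ve^{-1}w,\qquad y=\xi+Y,
\]
and we collect the unknowns in
\[
v:=\big(Y,DY,\nabla Y,\ w,Dw,\nabla w,\ m\nu,D\nu,\nabla\nu\big).
\]
Recall that $2\Lambda/\ve=\kappa m$, that $A$ has no mixed $\theta y$-components, and that $\gamma$ has no $\theta$-components. By \eqref{Eq:Box}, the linearizations of the $b$-, $\theta$- and $y$-equations are
\begin{align*}
(D^2+D-\Delta+m^2)(f\nu)&=\kappa mf\,Dw+\mc O(Y,DY,\nabla Y),\\
(D+1)\big[f^2(Dw+\kappa m\nu)\big]-\dv(f^2\nabla w)&=\ve\,\mc O(t^2\Box Y,Y,DY,\nabla Y),\\
\mc J_\gamma Y&=\mc O(\nu,D\nu,\nabla\nu)+\ve\,\mc O(t^2\Box w,v)+\ve^2\mc O(t^2\Box Y).
\end{align*}
The second line gives
\[
\ve t^2\Box w=2\Lambda D\nu+\ve\,\mc O(v)+\ve^2\mc O(t^2\Box Y).
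\]
We insert this into the third line and solve for $\Box Y$, which is possible for small $\ve$. Note also that $\nu=\ve\,\mc O(v)$. Write the equation $\mc J_\gamma Y=0$ as $(D^2+D-\Delta)Y=\mc P(Y,DY,\nabla Y)$. We arrive at
\begin{align}
(D^2+D-\Delta)Y&=\mc P(Y,DY,\nabla Y)+a_0D\nu+\mc O(\nabla\nu)+\ve\,\mc O(v),\label{Eq:Y}\\
(D+\psi)(Dw+\kappa m\nu)&=f^{-2}\dv(f^2\nabla w)+\ve\,\mc O(v),\label{Eq:w}\\
(D+\psi)D\nu+m(m\nu-\kappa Dw)&=\Delta\nu+\mc O(Y,DY,\nabla Y,\nabla\nu)+\ve\,\mc O(v),\label{Eq:nu}
\end{align}
where $a_0=a_0(\xi)$ is a smooth vector independent of $\ve$.

As a first-order system for $v$, this has the form \eqref{Eq:Sym}. The only unbounded coefficients form the skew-symmetric matrix
\[
\mathsf K=m\begin{pmatrix}0&-\kappa&0\\ \kappa&0&-1\\0&1&0\end{pmatrix},
\]
which acts on $(Dw,D\nu,m\nu)$. The matrix $\mathsf B$ is bounded in every $C^k$ as $\ve\to0$. Thus Lemma \ref{Lem:Energy} applies uniformly in $\ve$.

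The symmetries give the exact solutions
\begin{equation}\label{Eq:Modes}
\nu=0,\qquad w=w_\infty+\ve Z\tau,\qquad Y=Z\xi,
\end{equation}
where $Z$ is a Killing field of $\R^{1,d}$ and the constant $w_\infty$ comes from dilations. They form the tangent space $\mc G$ to the family $U_{p,L}$ at $U_*$.

\subsection{Time evolution of the linearized problem}
We now let $\ve\to0$ and filter out the fast oscillation, as in Schochet's treatment of singular limits \cite{Sch}.

\begin{proposition}\label{Prop:Linear}
For all sufficiently small $\ve$, the linearization of Eq.~\eqref{Eq:WM} at $U_*$ is stable modulo $\mc G$.
\end{proposition}

\begin{proof}
All norms are taken on $\B_1$. Fix $k$ so large that Lemma \ref{Lem:Energy} applies to \eqref{Eq:Y}--\eqref{Eq:nu} for all small $\ve$, that Lemma \ref{Lem:Decay} applies to $\mc J_\gamma Y=0$ with some rate $\omega\leq\frac12$, and that Lemma \ref{Lem:Slow} applies. For fixed $\ve$, the quantity $\|v\|_{H^k}$ is an equivalent norm on $\mc H^k$. So it suffices to find $\tau_1$ such that
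\begin{equation}\label{Eq:Contract}
\dist_{H^k}\big(v(\tau_1),\mc G\big)\leq\tfrac12\|v(0)\|_{H^k}
\end{equation}
for all small $\ve$ and all solutions. Suppose that, for a given $\tau_1$, this fails along a sequence $\ve\to0$ for solutions with $\|v(0)\|_{H^k}=1$. We suppress the index of the sequence. Below, $C$ is independent of $\ve$ and $\tau_1$.

\smallskip
\emph{Step 1: Compactness.} By Lemma \ref{Lem:Energy} i), $v$ is bounded in $H^k\subset C^3$ on $[0,\tau_1]$, uniformly in $\ve$. In particular, $\nu$, $\nabla\nu$ and $\Delta\nu$ tend to zero uniformly. Define
\[
P:=Dw+\kappa m\nu,\qquad \sigma:=m\nu-\kappa Dw,\qquad \zeta:=\sigma+ic^{-1}D\nu,
\]
so that
\begin{equation}\label{Eq:Invert}
Dw=c^2(P-\kappa\sigma),\qquad m\nu=c^2(\sigma+\kappa P).
\end{equation}
By \eqref{Eq:Y} and \eqref{Eq:w}, the functions
\[
Y,\quad\nabla Y,\quad DY-a_0\nu,\quad w,\quad\nabla w,\quad\nabla^2w,\quad P
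\]
and their first derivatives in $(\tau,\xi)$ are bounded uniformly in $\ve$. After passing to a subsequence they converge uniformly on $[0,\tau_1]\times\overline\B_1$. Then so do $DY$ and, by \eqref{Eq:w}, $DP$.

Next, $D\sigma=mc^{-2}D\nu-\kappa DP$. Together with \eqref{Eq:nu} this gives
\[
D\zeta=-\frac{im}{c}\zeta-\frac\psi2(\zeta-\bar\zeta)+F,
\]
where $F$ converges uniformly. Hence $z:=e^{im\tau/c}\zeta$ satisfies
\begin{equation}\label{Eq:z}
Dz=-\frac\psi2z+\frac\psi2e^{2im\tau/c}\bar z+e^{im\tau/c}F .
\end{equation}
So $z$ also has bounded first derivatives, and we may assume that it converges uniformly.

\smallskip
\emph{Step 2: The limit.} We mark limits with a superscript $0$. The initial values of $Y^0$, $DY^0$, $\nabla Y^0$, $w^0$, $\nabla w^0$, $P^0$ and $z^0$ are bounded by $C$ in $H^k$. By the Riemann--Lebesgue lemma, the last two terms in Eq.~\eqref{Eq:z} tend to zero in the sense of distributions, and so does $\zeta$. This has three consequences.

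First, $Dz^0=-\frac\psi2z^0$, that is, $D(e^{\tau/2}fz^0)=0$. Therefore $|z^0|\leq Ce^{-\tau/2}$.

Second, by \eqref{Eq:w} and \eqref{Eq:Invert}, the pair $(w^0,P^0)$ solves Eq.~\eqref{Eq:Slow}. Lemma \ref{Lem:Slow} gives a constant $w_\infty$ with $|w_\infty|\leq C$ and
\[
|w^0-w_\infty|+|\nabla w^0|+|P^0|\leq Ce^{-\tau/2}.
\]

Third, Eq.~\eqref{Eq:Y} gives $\mc J_\gamma Y^0=0$. By Proposition \ref{Prop:Base} and Lemma \ref{Lem:Decay}, there is a Killing field $Z$ of size at most $C$ such that $Y^0-Z\xi$ and its first derivatives are bounded by $Ce^{-\omega\tau}$.

\smallskip
\emph{Step 3: Conclusion.} Let $\tilde v$ be the vector associated with the exact solution \eqref{Eq:Modes} for these $Z$ and $w_\infty$. Then $\|\tilde v(0)\|_{H^k}\leq C$. By Step 2, \eqref{Eq:Invert} and $|\zeta|=|z|$, all sufficiently late members of the sequence satisfy
\[
\|v(\tau)-\tilde v(\tau)\|_{L^\infty}\leq Ce^{-\omega\tau},\qquad0\leq\tau\leq\tau_1 .
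\]
Lemma \ref{Lem:Energy} ii) gives $\|v(\tau_1)-\tilde v(\tau_1)\|_{H^k}\leq Ce^{-\omega\tau_1}$. Since $C$ does not depend on $\tau_1$, this contradicts the failure of \eqref{Eq:Contract} if $\tau_1$ was chosen large enough.
\end{proof}

\subsection{The nonlinear Cauchy problem}
Fix $\ve\leq\ve_0$ as in Proposition \ref{Prop:Linear}, and then $\Lambda'$ and $N$ as in Proposition \ref{Prop:Target}. Fix $k$ and $R'\in(1,\frac65)$ for which Lemma \ref{Lem:Decay} applies to the linearization at $U_*$ on $\B_{R'}$, and let $1<R<R'$.

\begin{proof}[Proof of Theorem \ref{Th:Main}]
\emph{Step 1: One scale.} Let $\tau_1$ be large and let $\delta_1$ be small depending on $\tau_1$. The constants $C$ in this step are independent of both. Suppose that
\begin{equation}\label{Eq:Hyp}
U[-1]=U_{0,L}[-1]+\mb F\ \text{ on }\B_R,\qquad |L-1|\leq\delta_1,\qquad\|\mb F\|_{\mc H^k_R}\leq\delta_1 .
\end{equation}
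Extend $\mb F$ to $\B_{R'}$ by a bounded extension operator that preserves smoothness. In similarity coordinates, Eq.~\eqref{Eq:WM} reads
\[
(D^2+D-\Delta)U=\Gamma(U)(\nabla U,\nabla U)-\Gamma(U)(DU,DU).
\]
Here $\Gamma$ does not depend on $\theta$, the difference $U_{0,L}-U_*$ is a smooth function of $\xi$ of size $O(\delta_1)$, and $H^k$ is an algebra. Hence $W=U-U_{0,L}$ solves the equation linearized at $U_*$, with a source whose $H^k$ norm is at most $C(\delta_1+\|\mb W\|)\|\mb W\|$.

By Duhamel's formula and a continuity argument, $W$ exists and is smooth on $[0,\tau_1+1]\times\overline\B_{R'}$. It differs there in $\mc H^k_{R'}$ by at most $C_{\tau_1}\delta_1\|\mb F\|$ from the linear solution with data $\mb F$. By Lemma \ref{Lem:Decay}, this linear solution is within $Ce^{-\omega\tau}\|\mb F\|$ of some $G\in\mc G$ with $\|\mb G(0)\|\leq C\|\mb F\|$. Since $\mc G$ is the tangent space of the family $U_{p,L}$, there are $p'=(T',x')$ and $L'\in\mc L$ with
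\[
|p'|+|L'-L|\leq C\|\mb F\|
\]
such that $U_{p',L'}-U_{0,L}$ equals $G$ up to an error of size $C_{\tau_1}\delta_1\|\mb F\|$. Altogether,
\begin{equation}\label{Eq:Step}
\big\|(\mb U-\mb U_{p',L'})(\tau)\big\|_{\mc H^k_{R'}}\leq\big(Ce^{-\omega\tau}+C_{\tau_1}\delta_1\big)\|\mb F\|,\qquad0\leq\tau\leq\tau_1+1 .
\end{equation}

By finite speed of propagation, $U$ does not depend on the extension of $\mb F$ in the region
\[
\Omega:=\big\{-1\leq t\leq-e^{-\tau_1-1},\ |x|\leq\min(-R't,\,R-1-t)\big\}.
\]
For large $\tau_1$ and small $\delta_1$, this region contains the slice $\{T'-e^{-\tau_1}\}\times(x'+\B_{Re^{-\tau_1}})$. Define
\[
U'(z):=U(p'+e^{-\tau_1}z)-(0,\tau_1,0).
\]
This is again a wave map, and the same transformation takes $U_{p',L'}$ to $U_{0,L'}$. So $U'[-1]=U_{0,L'}[-1]+\mb F'$ on $\B_R$. By \eqref{Eq:Step}, we can fix first $\tau_1$ and then $\delta_1$ so that $\|\mb F'\|_{\mc H^k_R}\leq\frac12\|\mb F\|_{\mc H^k_R}$.

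\smallskip
\emph{Step 2: Iteration.} Start with $p_0=0$, $L_0=1$ and $\|\mb F_0\|=\delta\leq\delta_0$, where $\delta_0$ is much smaller than $\delta_1$. Repeating Step 1 produces $\mb F_j$, $L_j$ and, in the original coordinates, points $p_j=(T_j,x_j)$ with
\[
\|\mb F_j\|\leq2^{-j}\delta,\qquad|L_{j+1}-L_j|\leq C2^{-j}\delta,\qquad|p_{j+1}-p_j|\leq C2^{-j}e^{-j\tau_1}\delta .
\]
In particular, \eqref{Eq:Hyp} holds at every stage. Let $p=\lim p_j$, $L=\lim L_j$ and $t_j=T_j-e^{-j\tau_1}$. In the rescaled coordinates of stage $j$, the point $p$ is within $C2^{-j}\delta$ of the origin. Therefore the part of $\mc C_p$ with $t_j\leq t\leq t_{j+1}$ lies in the corresponding copy of $\Omega$. The solutions on these parts have matching Cauchy data, which proves i).

On the $j$-th part, $T-t$ is comparable to $e^{-j\tau_1}$. By \eqref{Eq:Step}, the scale-invariant norms of $U-U_{p,L}$ are bounded there by a constant times $2^{-j}\delta$. This is ii), with $\omega_0=\log2/\tau_1$.

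Finally, along $x=x_0$ the $b$- and $y$-components of $U_{p,L}$ are constant, and $(T-t)\partial_tU_{p,L}=\partial_\theta$. So iii) follows from ii) and Sobolev embedding.
\end{proof}

\appendix

\section{Proofs of Propositions \ref{Prop:Warp} and \ref{Prop:Target}}\label{Sec:Curv}

\noindent Let $g=db^2+h_b$ on the product of an interval with a closed manifold $\Sigma$. A dot now denotes $\partial_b$, and $A_b=\frac12\dot h_b$ is the second fundamental form of the level sets. Every $2$-plane has an orthonormal basis $X+n\partial_b$, $Y$, with $X\perp Y$ tangent to $\Sigma$ and $n\in\R$. By the Gauss, Codazzi and Riccati equations, its sectional curvature is
\begin{equation}\label{Eq:Curv}
\begin{split}
K={}&\langle R^{h_b}(X,Y)Y,X\rangle-\big[A_b(X,X)A_b(Y,Y)-A_b(X,Y)^2\big]\\
&+2n\big[(\nabla_YA_b)(X,Y)-(\nabla_XA_b)(Y,Y)\big]-n^2\big(\dot A_b-A_bh_b^{-1}A_b\big)(Y,Y),
\end{split}
\end{equation}
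where $\nabla$ is the connection of $h_b$. Let $h_S$ be the round metric of $\Sp^{d+1}$.

\begin{proof}[Proof of Proposition \ref{Prop:Warp}]
Choose $\chi\in C_c^\infty(\frac12,2)$ with $0\leq\chi\leq1$ and $\chi=1$ near $1$. Put $\hat h_r=h_S+\chi(r/r_0)(h-h_S)$ and $h_r=\sinh^2(r)\hat h_r$. For $r\leq r_0/2$ the metric is hyperbolic. For $r\geq r_0/2$, in norms taken with respect to $h_r$,
\[
R^{h_r}=O(r_0^{-1}),\qquad A_r=h_r+O(r_0^{-1}),\qquad\nabla A_r=O(r_0^{-1}),\qquad\dot A_r=2h_r+O(r_0^{-1}).
\]
The constants depend only on the stated quantities. By \eqref{Eq:Curv}, $K=-|X|^2-n^2+O(r_0^{-1})=-1+O(r_0^{-1})$.
\end{proof}

If we multiply this metric by $\sinh^{-2}r_0$, the hypersurface $r=r_0$ acquires the induced metric $h$ and the second fundamental form $\cosh(r_0)\,h$. We will glue along such hypersurfaces by means of the following lemma, a smooth form of a familiar principle for upper curvature bounds, cf.~\cite{Kos}.

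\begin{lemma}\label{Lem:Glue}
Let $g^\pm=db^2+h_b^\pm$ be negatively curved near $b=0$, with $h_0^-=h_0^+$ and $0<A_0^-<A_0^+$. For small $\delta>0$ there is a smooth negatively curved metric that equals $g^-$ for $b\leq-\delta$ and $g^+$ for $b\geq\delta$.
\end{lemma}

\begin{proof}
Write $h_b^+-h_b^-=2bE_b$, so that $E_0=A_0^+-A_0^->0$. Choose a smooth $\varphi_1$ with $\varphi_1=0$ on $(-\infty,-1]$, $\varphi_1(b)=b$ on $[1,\infty)$ and $\varphi_1''>0$ on $(-1,1)$. Set $\varphi(b)=\delta\varphi_1(b/\delta)$ and $h_b=h_b^-+2\varphi(b)E_b$.

Suppose that along a sequence $\delta\to0$ there are planes at levels $|b|\leq\delta$ with $K\geq0$. We may assume that the base points and the bases of these planes converge, and that $\varphi'(b)\to\lambda\in[0,1]$. Then $h_b\to h_0$ in $C^2$, $A_b\to A_0^-+\lambda E_0$ in $C^1$, and
\[
\dot A_b-\varphi''E_b\to\dot A^-_0+2\lambda\dot E_0 .
\]
By \eqref{Eq:Curv}, $K=K'-n^2\varphi''E_b(Y,Y)\leq K'$, where $K'$ converges. If $\lambda=0$ or $\lambda=1$, its limit is a sectional curvature of $g^-$ or $g^+$, and so is negative. If $0<\lambda<1$, then $\varphi''\to\infty$, and $K\geq0$ forces $n\to0$. The limit of $K'$ is then the first line of \eqref{Eq:Curv} with $A_0^-+\lambda E_0$ in place of $A_b$. The determinant is monotone on positive forms, so this is at most a sectional curvature of $g^-$. In each case we contradict $K\geq0$.
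\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Target}]
Use $\vartheta=\ve\theta\in\R/\Z$ and $y\in\overline\B_{5/4}$ as coordinates on a tube in $\Sigma=\Sp^{d+1}$. Let $0\leq\chi\leq1$ be a cutoff, supported in the interior of the tube, with $\chi=1$ for $|y|\leq\frac65$. We extend the tensors of \eqref{Eq:Metric} to $\Sigma$ by
\[
h=\chi(\gamma+\ve^2\gamma_1)+(1-\chi)h_S,\qquad
\tilde A=\chi A+(1-\chi)\Lambda h_S,\qquad
\tilde B=\frac{\chi m^2|dy|^2}{d-\rho^2}+\Lambda'\tilde A .
\]
As $\ve\to0$, the tensor $\gamma+\ve^2\gamma_1$ converges smoothly to the metric $\gamma+f^2d\vartheta^2$. So there are constants $\ve_0,c_0,K_0,r_*>0$, independent of $\Lambda$ and $\kappa$, such that for $\ve\leq\ve_0$:
\begin{itemize}
\item $\tilde A\geq c_0\Lambda h$;
\item the sectional curvatures of $h$ are at most $K_0$;
\item Proposition \ref{Prop:Warp} with $\delta=\frac12$ applies, for all $r_0\geq r_*$, to all metrics $C^2$-close to $h$.
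\end{itemize}
Fix $\Lambda$ with $c_0^2\Lambda^2\geq K_0+1$ and $c_0\Lambda>\cosh r_*$.

Now fix $\kappa$ and $\ve\leq\ve_0$, and let $h_b=h+2b\tilde A+b^2\tilde B$. At $b=0$, Eq.~\eqref{Eq:Curv} gives
\[
K\leq-|X|^2+C|n||X|+(C-c_0\Lambda\Lambda')n^2,
\]
with $C$ independent of $\Lambda'$. This is negative for large $\Lambda'$. Hence, for a small $b_1>0$, the metric $db^2+h_b$ is negatively curved for $|b|\leq2b_1$, the forms $A_b$ satisfy $A_b>\cosh(r_*)h_b$ there, and the third property above applies to $h_{\pm b_1}$.

At $b=-b_1$ we attach the ball $\{r\leq r_*\}$ of the rescaled metric from Proposition \ref{Prop:Warp}, applied to $h_{-b_1}$ with $r_0=r_*$. At $b=b_1$ we attach the exterior $\{r\geq r_0\}$ of the rescaled metric for $h_{b_1}$, with $r_0$ so large that $\cosh(r_0)h_{b_1}>A_{b_1}$. At both junctions the second fundamental form is positive and jumps upward. By Lemma \ref{Lem:Glue} we can smooth them without changing the metric for $|b|\leq b_0:=b_1/2$. The result is a negatively curved metric on $\R^{d+2}$ that has constant curvature outside a compact set, and closing up yields $N$.
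\end{proof}

\section{Proof of \eqref{Eq:Nonzero}}\label{Sec:Comp}

\noindent By $O(d)$-invariance we may replace the index $1$ in both quantities by $l$ and sum over $l=1,\dots,d$.

\subsection*{The first quantity}
Put $a=d-2$, and for functions of $s$ let $J[F]:=I[F+2sF']$. By \eqref{Eq:Moments}, $J[s^n]=(d/2)_n/(1/2)_n$. Since $\sum_l|\beta_l|^2=d-2s+s^2$, we have $dQ=4aJ[F]$ with
\[
F=\frac{d-2s+s^2}{(a+s)^2}=\frac{a-2}{2a}-\frac a{a+s}+\frac{a+2}{2a}\cdot\frac{ad+s^2}{(a+s)^2}.
\]
For $d=3$, the functional $I$ is the mean over the unit sphere, and $J[F]=F(1)+2F'(1)=-\frac12$.

Let $d\geq4$. Checking on powers of $s$ shows that $J[(d-s)H+2s(1-s)H']=0$ for all smooth $H$. For $H=(a+s)^{-1}$ this says that $J$ annihilates the last term of $F$. We expand the middle term in powers of $s$, which is allowed as $a\geq2$, and apply Pfaff's transformation. This gives
\[
J\Big[\frac a{a+s}\Big]={}_2F_1\Big(1,\frac d2;\frac12;-\frac1a\Big)=\frac{d-2}{d-1}\,{}_2F_1\Big(1,\frac{1-d}2;\frac12;\frac1{d-1}\Big)=\frac{d-2}{d-1}\sum_{n\geq0}c_n,
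\]
where
\[
c_0=1,\qquad\frac{c_{n+1}}{c_n}=\frac{2n+1-d}{(2n+1)(d-1)}.
\]
Thus $c_1=-1$, $c_2=\frac{d-3}{3(d-1)}$, and $|c_{n+1}|\leq\frac13|c_n|$ for $n\geq2$. In particular $\sum c_n\geq c_2/2>0$, so $J[F]<0$ for $d=4$. For $d\geq5$ we have $c_3\leq0$, hence $\sum c_n\leq c_2$ and
\[
J[F]\geq\frac{d-4}{2(d-2)}-\frac{(d-2)(d-3)}{3(d-1)^2}.
\]
This equals $\frac1{24}$ for $d=5$. It is positive for $d\geq6$ because then $3(d-4)\geq2(d-3)$. Hence $Q\neq0$ for all $d\geq3$.

\subsection*{The second quantity}
Let $\phi=d-s$ and $q=\gamma_2$. Differentiating $\mc E_q(\xi+\lambda\phi e_l)$ twice in $\lambda$ gives, with no sum over $l$,
\[
\mc E_q''(Y_l,Y_l)=I\Big[\tfrac12\phi^2\pi^{ij}\partial_l^2q_{ij}+2\phi\,\pi^{ij}\partial_j\phi\,\partial_lq_{il}+q_{ll}\,\pi^{ij}\partial_i\phi\,\partial_j\phi\Big].
\]
From $q_{ij}=\delta_{ij}-(s\delta_{ij}-\xi_i\xi_j)/(d-1)$ we find
\[
\Delta q_{ij}=-2\delta_{ij},\qquad\sum_l\partial_lq_{il}=\xi_i,\qquad\sum_lq_{ll}=\phi .
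\]
Moreover, $\sum_i\pi^{ii}=\phi$ and $\pi^{ij}\partial_j\phi=-2(1-s)\xi^i$. After summation over $l$ the last two terms cancel, and \eqref{Eq:Moments} yields
\[
\sum_l\mc E_q''(Y_l,Y_l)=-I[(d-s)^3]=-\frac{4d(d+2)(5d-1)}{105}\neq0 .
\]

\end{document}
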